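\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{parts}{\begin{list}{}{\setlength{\labelwidth}{1.8\parindent}%
 \setlength{\labelsep}{.5\parindent}\setlength{\leftmargin}{2.3\parindent}%
 \setlength{\itemsep}{0pt}}}{\end{list}}
\newenvironment{notation}{\begin{list}{}{\setlength{\labelwidth}{4\parindent}%
 \setlength{\labelsep}{\parindent}\setlength{\leftmargin}{5\parindent}%
 \setlength{\itemsep}{2pt}}}{\end{list}}
\newcommand{\Part}[1]{\item[\upshape#1]}
\newcommand{\Step}[1]{\par\smallskip\noindent\emph{#1}\enspace}

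\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{{\bar\QQ}}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\gm}{\mathfrak m}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Degrees on Calabi--Yau varieties]{Arithmetic and Dynamical Degrees on Calabi--Yau Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kawaguchi--Silverman conjecture predicts that heights along a Zariski
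dense orbit grow at the exponential rate given by the dynamical degree. We
prove it for all automorphisms of klt Calabi--Yau pairs, in every dimension.
It follows for all surjective endomorphisms of smooth projective varieties
with numerically trivial canonical class. The proof rests on a structure
theorem: up to a generically finite cover, an automorphism with no invariant
rational function is a product of an automorphism of an abelian variety, maps
of dynamical degree one, and maps with the dynamical degrees of a
hyperk\"ahler automorphism. We use the recent proof of the existence of good
minimal models.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety of dimension $d$ over $\Qbar$ and let
$f:X\to X$ be a surjective morphism. Fix an ample divisor $H$ and an associated
height $h_H\ge1$.

\begin{definition}
For $0\le j\le d$ put
\[
 \lambda_j(f)=\lim_{n\to\infty}\bigl((f^n)^*H^j\cdot H^{d-j}\bigr)^{1/n}.
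\]
The \emph{dynamical degree} of $f$ is $\delta(f)=\lambda_1(f)$. For a dominant
rational map, one computes the same numbers on the graphs of the iterates.
\end{definition}

\begin{definition}
The \emph{arithmetic degree} of $x\in X(\Qbar)$ is
\[
 \alpha(f,x)=\lim_{n\to\infty}h_H\bigl(f^n(x)\bigr)^{1/n}.
\]
\end{definition}

This limit exists and is at most $\delta(f)$; see \cite{KS1,KS2}.

\begin{conjecture}[Kawaguchi--Silverman \cite{KS2}]\label{conj}
If the orbit of $x$ is Zariski dense in $X$, then $\alpha(f,x)=\delta(f)$.
\end{conjecture}

Silverman \cite{Sil} proved the conjecture for abelian varieties, completing
the work on isogenies in \cite{KS1}. Lesieutre and Satriano \cite{LS} proved it
for hyperk\"ahler manifolds. By the Beauville--Bogomolov decomposition, this
leaves the strict Calabi--Yau manifolds as the missing case with $K_X\equiv0$.
For these, \cite{LS} gives partial results in dimension three. The conjecture is
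also known for endomorphisms of smooth surfaces \cite{MSS}, and \cite{Mat}
surveys further cases. In general, Song, Xie and Yang \cite{SXY} show that the
arithmetic degree of a dense orbit is one of the ratios
$\lambda_j(f)/\lambda_{j-1}(f)$. The problem is to exclude the smaller ratios.
We do this for Calabi--Yau varieties in the broad sense.

\begin{definition}
A \emph{Calabi--Yau pair} is a projective klt pair $(X,\Delta)$, with $\Delta$
an effective $\QQ$-divisor, such that $K_X+\Delta\equiv0$. An
\emph{automorphism} of the pair is an automorphism of $X$ that preserves
$\Delta$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $f$ be an automorphism of a Calabi--Yau pair $(X,\Delta)$ over $\Qbar$. If
$x\in X(\Qbar)$ has Zariski dense orbit, then $\alpha(f,x)=\delta(f)$.
\end{theorem}

\begin{corollary}\label{cor:endo}
Conjecture~\ref{conj} holds for every surjective endomorphism of a smooth
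projective variety with $K_X\equiv0$.
\end{corollary}

The arithmetic statement comes from the following geometric one.

\begin{theorem}\label{thm:structure}
Let $f$ be an automorphism of a complex Calabi--Yau pair $(X,\Delta)$ with no
nonconstant invariant rational function. After replacing $f$ by an iterate,
there is a dominant generically finite map
\[
 A\times Y_1\times\dots\times Y_s\dto X
\]
under which $f$ lifts to a product $f_A\times f_1\times\dots\times f_s$ of
birational maps. Here $A$ is an abelian variety, and each $Y_i$ is an
irreducible Calabi--Yau or irreducible symplectic variety. Whenever
$\delta(f_i)>1$, the following hold.
\begin{parts}
\Part{(a)} $Y_i$ has even dimension $2k$, and
$\lambda_j(f_i)=\delta(f_i)^{\min\{j,\,2k-j\}}$.
\Part{(b)} There is an equivariant, dominant, generically finite map from $Y_i$
to a terminal projective variety $V$ on which $f_i$ acts as an automorphism.
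On $V$ there are nef classes $D_\pm$ with
$f_i^*D_\pm\equiv\delta(f_i)^{\pm1}D_\pm$ such that $D_++D_-$ is big.
\end{parts}
\end{theorem}

\begin{remark}
If $\dim X=3$, $\delta(f)>1$, and no iterate of $f$ preserves a nontrivial
fibration, then the cover has a single factor, and (a) forces it to be abelian.
So such a map always comes from a torus, as do the examples of Oguiso and
Truong \cite{OT}.
\end{remark}

\begin{remark}
We rely on the existence of good minimal models, proved in the recent preprints
\cite{OAI,HJL}. It is used in Propositions~\ref{prop:split}
and~\ref{prop:parallel}(a). Our argument does not settle Conjecture~\ref{conj}
for automorphisms of arbitrary varieties, or for birational maps of Calabi--Yau
varieties.
\end{remark}

On a hyperk\"ahler manifold, part (b) comes from the Beauville--Bogomolov form.
A general Calabi--Yau variety has no such form, and we argue by contradiction.
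Suppose that a nef eigenclass $D$ has numerical dimension $k<d/2$. We show that
$c_2\cdot D^k\cdot H^{d-k-2}\le0$. Hence the cotangent bundle is almost flat for
the polarization $H+tD$ when $t$ is large. A nonlinear elliptic equation turns
this into positivity: the cotangent bundle becomes weakly positive after
twisting by a divisor of arbitrarily small volume. A jet argument then produces
an invariant structure on the projectivized cotangent bundle, and the holonomy
group forbids such a structure.

Several tools are borrowed. Comparing jets on a $\PP^1$-bundle over $Y\times Y$
with determinants of Frobenius direct images is an idea from the nonvanishing
proof in \cite{OAI}; see also \cite{HJL}. What we add is the use of $f\times1$
and $1\times f$ to identify the resulting fibration. Lemma~\ref{lem:gap} is an
equivariant form of the gap method of \cite{EKL,AI}. Upper bounds for $c_2$
obtained from positivity of the cotangent bundle appear in \cite{HP} and, for
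threefolds, in \cite{Xu}. The final height argument is the usual one; see
\cite{LS}.

Section~\ref{sec:notation} fixes notation and Section~\ref{sec:prelim} collects
general tools. In Section~\ref{sec:split} we split $f$ as a product.
Sections~\ref{sec:inv}--\ref{sec:num} study one irreducible factor, and
Section~\ref{sec:proof} deduces the theorems. Two auxiliary results, stated in
Section~\ref{sec:prelim}, are proved in Section~\ref{sec:aux}.

\section{Notation}\label{sec:notation}

We work over $\CC$ unless we say otherwise. Below, $Y$ is a smooth projective
variety of dimension $n$ with an automorphism $f$.

\begin{notation}
\item[$L\le M$] the class $M-L$ is pseudo-effective.
\item[$c$-tame] a big class $L$ is $c$-tame if $f^*L\le cL$. We always take
$c\ge1$.
\item[$\wid(L)$] the supremum of the multiplicities, at a very general point,
of effective $\QQ$-divisors $\QQ$-linearly equivalent to the big divisor $L$.
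It is monotone for $\le$.
\item[$\e(L)$] the supremum of the $\sigma$ such that some $mL$ separates jets
of order at least $\sigma m$ at a very general point. Counting jets gives
$\e(L)^n\le\vol(L)\le\wid(L)^n$.
\item[$\nu(D)$] the numerical dimension of a nef class $D$.
\item[$\PP(E)$] the bundle of rank one quotients of $E$, with projection $\pi$
and tautological class $\zeta$. We omit $\pi^*$.
\item[$E\tw N$] the formal twist of $E$ by a real class $N$. It is \emph{weakly
positive} if, for every $\QQ$-divisor $N'$ with $N'-N$ big, the bundle
$\Sym^kE\otimes\Ocal(kN')$ is generically globally generated for divisible $k$.
Equivalently, the stable base locus of each $\zeta+N'$ does not dominate $Y$.
This property passes to exterior powers \cite[Section~2.3]{Vie}.
\end{notation}

A \emph{fibration} is a dominant rational map $Y\dto S$ with irreducible general
fibre. It is \emph{nontrivial} if $0<\dim S<n$. We call $f$ \emph{primitive} if
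no iterate preserves a nontrivial fibration. A \emph{pseudo-automorphism} is a
birational self-map that is an isomorphism in codimension one. A \emph{regular
model} of a birational map is a smooth projective model on which the map is an
automorphism.

\begin{remark}\label{rem:chow}
The base of a fibration preserved by an automorphism has a regular model: take
the closure of the family of fibres in the Chow variety, and resolve
equivariantly.
\end{remark}

A big real class $N$ can be replaced by a $\QQ$-divisor $N'$ with
$N\le N'\le2N$. This changes only constants, and we do it without comment.

\section{Preliminary material}\label{sec:prelim}

We quote the following results. A cover is \emph{quasi-\'etale} if it is finite
and \'etale in codimension one.

\begin{theorem}\label{thm:quoted}
\begin{parts}
\Part{(a)} \textup{\cite{OAI,HJL}} A projective klt pair with pseudo-effective
log canonical divisor has a good minimal model.
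\Part{(b)} \textup{\cite{Dru,GGK,HP}} A projective klt variety with $K\equiv0$
has a quasi-\'etale cover $A\times\prod Y_i$, where $A$ is abelian and each
$Y_i$ is irreducible Calabi--Yau or irreducible symplectic. The $Y_i$ have
canonical singularities and trivial canonical class. Their quasi-\'etale covers
are of the same type and carry no reflexive $1$-forms.
\Part{(c)} \textup{\cite{GGK}} Such a factor $Y$, of dimension $d$, has a
Ricci-flat K\"ahler metric on $Y_{\rm reg}$ with holonomy $\mathrm{SU}(d)$ or
$\mathrm{Sp}(d/2)$. Saturated subsheaves of degree zero in its tensor sheaves
are parallel. In particular $T_Y$ is stable.
\end{parts}
\end{theorem}

Our first lemma bounds spaces of sections, in any characteristic.

\begin{lemma}\label{lem:count}
Let $U$ be a smooth variety of dimension $n$. Let $\Gamma\subset U$ be a smooth
complete curve whose normal bundle is a direct sum of line bundles of degree
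$q>0$. Let $E$ be a vector bundle on $U$ such that all line subbundles of
$E|_\Gamma$ have degree at most $\mu$, where $\mu\ge0$. Then
\[
 h^0(U,E)\le\rank(E)\,(\mu+1)(\mu/q+1)^{n-1}.
\]
\end{lemma}

\begin{proof}
Filter the sections by their order along $\Gamma$. The $j$-th graded piece
embeds in the sections of a sum of $\binom{j+n-2}{n-2}$ twists of $E|_\Gamma$ by
line bundles of degree $-jq$. A nonzero section of such a twist vanishes at a
point to order at most $\mu-jq$. So only $j\le\mu/q$ contribute, and each twist
has at most $\rank(E)(\mu+1)$ independent sections.
\end{proof}

The next lemma turns a gap between $\e(L)$ and $\wid(L)$ into an invariant
fibration.

\begin{lemma}\label{lem:gap}
Let $L$ be a big $\QQ$-divisor on a smooth projective $n$-fold $Y$, let $c\ge1$,
and put $\Lambda=3(c+1)$. Suppose that $\e(L)<s$ and $\Lambda^ns<\wid(L)$. Then
$Y$ has a nontrivial fibration such that:
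\begin{parts}
\Part{(a)} it is preserved by every automorphism $g$ with $g^*L\le cL$;
\Part{(b)} along a very general fibre, some effective $\QQ$-divisor
$G\sim_\QQ L$ has multiplicity at least $s$.
\end{parts}
In particular, if $f$ is primitive and $L$ is $c$-tame, then
$\wid(L)\le\Lambda^n\vol(L)^{1/n}$.
\end{lemma}

\begin{proof}
For very general $y$, let $\Bs_t(y)$ be the intersection of the supports of all
effective $G\sim_\QQ L$ with multiplicity greater than $t$ at $y$. If $y$ is
isolated in $\Bs_t(y)$, then Nadel vanishing, applied to powers of the base
ideal, gives $\e(L)\ge t$. So for $s\le t\le\Lambda^ns$, the dimension of
$\Bs_t(y)$ at $y$ lies between $1$ and $n-1$. It is nondecreasing in $t$. Hence
it has a constant value $k$ on some interval $[t_0,\Lambda t_0]$ with
$t_0\ge s$.

Take $t\in[t_0,(c+1)t_0]$ and a $k$-dimensional component $F\ni y$ of
$\Bs_t(y)$. By the differentiation lemma (\cite[Proposition~2.3]{EKL},
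\cite[Lemma~2.18]{AI}), a divisor $G$ of multiplicity greater than $3t$ at $y$
has multiplicity at least $2t$ along $F$. Thus $\Bs_t(y')\subset\Bs_{3t}(y)$ for
all $y'\in F$. By dimension, $F$ is a component of $\Bs_{3t}(y)$. A very general
$y'\in F$ is very general in $Y$, so $\Bs_t(y')$ coincides with $F$ near $y'$.
It follows that $\Bs_t(y)$ has a unique component $F(y)$ through a very general
$y$, that $F(y)$ does not depend on $t$ in our range, and that $F(y')=F(y)$ for
very general $y'\in F(y)$. So the $F(y)$ are the fibres of a fibration, and (b)
holds.

If $g^*L\le cL$, then $(c+1)L-g^*L$ is equivalent to an effective $\QQ$-divisor
that misses $y$. Hence $\Bs_{t_0}(y)\subset g^{-1}\Bs_{(c+1)t_0}(gy)$ near $y$.
This gives $gF(y)=F(gy)$.
\end{proof}

We also need a minimal model program on which $f$ continues to act.

\begin{lemma}\label{lem:mmp}
Let $f$ be an automorphism of a smooth projective variety $W$. Assume that no
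root of unity other than $1$ is an eigenvalue of $f^*$ on $N^1(W)$. Let $H$ be
ample, let $\e>0$ be rational, and put $H_i=(f^i)^*H$ and
$A_n=(H_1+\dots+H_n)/n$. If $n$ is large, then every step of any
$(K_W+\e A_n)$-minimal model program contracts a ray fixed by $f$. Hence $f$
acts as an automorphism on every variety in the program.
\end{lemma}

\begin{proof}
Let $d=\dim W$. Choose divisors $D_1,\dots,D_\rho$ of the form $f^*M-M$ that
span $(f^*-1)N^1(W)$, and choose a rational $\eta>0$ such that all
$\e H\pm\eta D_j$ are ample. Suppose that the rays contracted so far are fixed,
and that we have reached $W'$. We keep the same names for strict transforms.

The divisors $(f^i)^*D_j$ were trivial on all these rays, so they are Cartier on
$W'$. Moreover, all earlier steps were negative for
$K+\e H_i\pm\eta(f^i)^*D_j$. So general boundaries in these classes, klt on $W$,
remain klt on $W'$. Let $\Gamma$ be a curve of minimal degree in the next ray,
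and put $v_i=(K+\e H_i)\cdot\Gamma$. The bound on the length of extremal rays
gives
\[
 \eta\,\bigl|(f^i)^*D_j\cdot\Gamma\bigr|\le v_i+2d .
\]
In particular $v_i\ge-2d$. The mean of $v_1,\dots,v_n$ is negative, so at least
half of them are at most $2d$. For these $i$, the integer vectors
$\bigl((f^i)^*D_j\cdot\Gamma\bigr)_j$ lie in a finite set that depends only on
$d$, $\rho$ and $\eta$. If $n$ is large, two of them coincide.

So $\Gamma$ defines a periodic, hence invariant, functional on
$(f^*-1)N^1(W)$. That is, $(f_*-1)^2\Gamma\equiv0$. Then
$f^i_*\Gamma\equiv\Gamma+i(f_*\Gamma-\Gamma)$ is effective for all $i\in\ZZ$,
which forces $f_*\Gamma\equiv\Gamma$.
\end{proof}

The last two tools are proved in Section~\ref{sec:aux}.

\begin{proposition}\label{prop:jets}
Given $n$ and $c$, there is $v_0>0$ with the following property. Let $f$ be an
automorphism of a smooth projective $n$-fold $Y$, with no nonconstant invariant
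rational function and no nonzero invariant rational vector field. Let $B$ be a
line bundle with $f^*B\cong B$. Suppose that there is a $c$-tame $\QQ$-divisor
$L$ with $v:=\vol(L)^{1/n}<v_0$ such that:
\begin{parts}
\Part{(i)} $\pm B\le L$ and $K_Y\le L$;
\Part{(ii)} $\wid(L)\le cv$;
\Part{(iii)} there are a birational morphism $U\to Y$, not necessarily proper,
and a curve $\Gamma\subset U$ as in Lemma~\ref{lem:count}, such that the
pullback of $T_Y\tw L$ to $\Gamma$ is nef, $L\cdot\Gamma>0$, and
$(L\cdot\Gamma)^n\le c\,v^nq^{n-1}$.
\end{parts}
Then there are an invariant fibration $Y\dto S$ with $\dim S<n$, an integer
$m\ne0$, and a nonzero rational section $u$ of $mB$ with $f^*u/u\in\CC(S)$.
\end{proposition}

\begin{proposition}\label{prop:curv}
Let $W$ be a smooth projective variety of dimension $d\ge3$, let $L$ be an ample
real class with $L^d=1$, and let $\tau>0$. Let $E$ be a vector bundle whose
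Harder--Narasimhan slopes for $L$ lie in $[-\tau,\tau]$, with
\[
 \bigl(2c_2(E)-c_1(E)^2\bigr)\cdot L^{d-2}\le\tau^2 .
\]
Then there is a pseudo-effective class $N$ on $W$ such that $\zeta+N$ is
pseudo-effective on $\PP(E)$ and $N\cdot L^{d-1}\le C\tau$. The constant $C$
depends only on $d$ and the rank of $E$.
\end{proposition}

\section{Splitting the automorphism}\label{sec:split}

Let $(X,\Delta)$ and $f$ be as in Theorem~\ref{thm:structure}. No iterate of $f$
has a nonconstant invariant function, so we may pass to iterates freely. The
variety $X$ has finitely many small $\QQ$-factorializations \cite{BCHM}, so we
may assume that it is $\QQ$-factorial.

We have $K_X+\Delta\sim_\QQ0$. Choose a rational $r$-canonical form $\varpi$
with divisor $-r\Delta$. Then $f^*\varpi$ is a constant multiple of $\varpi$.
For a normalized divisorial valuation $v$ of a finite extension of $\CC(X)$, put
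\[
 a(v)=1+\ord_v(\varpi)/r .
\]
This number is always positive, and it is at most $1$ for prime divisors on $X$.

\begin{proposition}\label{prop:split}
There are a klt variety $X_0$ birational to $X$, on which $\varpi$ has no zeros
or poles, and a Galois quasi-\'etale cover $\hat X=A\times\prod Y_i\to X_0$ as
in Theorem~\ref{thm:quoted}(b), with the following properties.
\begin{parts}
\Part{(a)} The Galois group $G$ preserves $\CC(A)$ and permutes the fields
$\CC(Y_i)$.
\Part{(b)} An iterate of $f$ lifts to a product $f_A\times\prod f_i$ that
commutes with $G$.
\Part{(c)} Each $f_i$ is a pseudo-automorphism with no periodic prime divisor
and no nonconstant invariant rational function. It has a regular model.
\end{parts}
\end{proposition}

\begin{proof}
Let $X'\to X$ be an equivariant log resolution. By \cite{Can}, $X'$ has finitely
many periodic prime divisors. Let $\Sigma$ be their sum. It contains the
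exceptional divisors and the strict transform of $\Delta$.

We claim that $\kappa(\Sigma)=0$. Otherwise $f$ acts linearly on a space
$H^0(m\Sigma)$ of dimension at least two. This gives a nonconstant function
$\phi$ such that either $\phi\circ f=\phi+1$, or $\phi\circ f=\gamma\phi$ with
$\gamma$ not a root of unity. In the first case put $k=\CC$. In the second,
embed a finitely generated field of definition in a local field $k$ with
$|\gamma|\ne1$ \cite[Lemma~4.1]{Tit}, and enlarge $k$ so that
$X'(k)\ne\emptyset$. As the pair is klt, $|\varpi|^{1/r}$ is a finite nonzero
measure on $X'(k)$. The map $f$ scales this measure by a constant, so it
preserves it. But $|\phi\circ f^n|$ tends to $0$ or $\infty$ almost everywhere,
contrary to Poincar\'e recurrence. (For a similar use of $p$-adic volumes, see
\cite{LB}.)

There is a klt boundary $\Delta'$ supported on $\Sigma$ such that
$K_{X'}+\Delta'$ is $\QQ$-linearly equivalent to an effective divisor with
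support $\Sigma$. Let $X_0$ be a good minimal model of $(X',\Delta')$. Since
$\kappa(\Sigma)=0$, the map $X'\dto X_0$ contracts exactly the components of
$\Sigma$. Hence $\varpi$ has no zeros or poles on $X_0$, and $f$ is a
pseudo-automorphism of $X_0$ with no periodic prime divisor.

Take a product cover of $X_0$. Any quasi-\'etale cover of it is dominated by a
product of covers of the factors. On such a cover, the summands $T_A$ and
$T_{Y_i}$ are therefore the images of the minimal central idempotents of the
endomorphism algebra of the tangent sheaf. So every pseudo-automorphism
preserves $T_A$ and permutes the $T_{Y_i}$. It then acts in the same way on the
relative algebraic closures of $\CC(A)$ and the $\CC(Y_i)$. On the Galois
closure, the compositum of these fields is thus Galois over $\CC(X_0)$. So the
Galois closure is again a product. We call it $\hat X$, and (a) holds.

The group $\pi_1(X_{0,\rm reg})$ is finitely generated, so an iterate of $f$
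preserves the subgroup that defines $\hat X$, and therefore lifts. A further
iterate centralizes $G$ and preserves each factor. This proves (b). A periodic
divisor or invariant function on $Y_i$ would give one on $X_0$. Finally, the
lift acts as an automorphism on the normalization of $X$ in $\CC(\hat X)$, so
Remark~\ref{rem:chow} provides regular models.
\end{proof}

\section{Invariant structures on an irreducible factor}\label{sec:inv}

In this section and the next two, $Y=Y_1$ is a factor with $\delta(f_1)>1$. We
put $d=\dim Y$ and write $f$ for $f_1$. The results apply equally to all
iterates of $f$.

\begin{proposition}\label{prop:parallel}
\begin{parts}
\Part{(a)} The map $f$ is primitive.
\Part{(b)} Every invariant saturated subsheaf of a tensor sheaf of $Y$ is
parallel.
\end{parts}
\end{proposition}

\begin{proof}
Let $W$ be any regular model, and let $\Sigma$ be the sum of its periodic prime
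divisors. The divisors that appear on only one of $W$ and $Y$ form a finite
invariant set. So $W\dto Y$ is a birational contraction, and it contracts
exactly $\Sigma$. In particular, $K_W$ is equivalent to an effective divisor
supported on $\Sigma$.

(a) Suppose that $f$ preserves a nontrivial fibration. We may choose $W$ so that
the fibration is an equivariant morphism $W\to S$ of regular models. Its general
fibre is not uniruled, so it has a good minimal model. Kawamata's theorem
\cite[Theorem~1.1]{Kaw} then gives $H^0(mK_{W/S})\ne0$ for some $m>0$. An
eigenvector of $f$ in this space has its divisor supported on $\Sigma$. The
canonical class of the foliation by fibres differs from $K_{W/S}$ by the
ramification divisor, which is invariant. So on $Y$ this foliation is a subsheaf
of $T_Y$ of degree zero. This contradicts stability.

(b) As $K_Y$ is trivial, it suffices to consider an invariant saturated subsheaf
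$\Fcal\subset\Omega_W^{\otimes m}$. Put $B=\det(\Omega_W^{\otimes m}/\Fcal)$.
Then $f^*B\cong B$, and $B$ is pseudo-effective by \cite{CP2}. We show that a
nonzero multiple of $B$ is equivalent to a divisor supported on $\Sigma$. Then
$\Fcal$ has degree zero on $Y$, and Theorem~\ref{thm:quoted}(c) applies.

Replace $Y$ by a small $\QQ$-factorialization, and denote pushforward to $Y$ by
a subscript. For $H$ ample on $W$, put
\[
 L=B+H/t+b\Sigma .
\]
For each integer $t$, take $b$ so large that $K_W\le L$ and
$\vol(L)=\vol(L_Y)$. These classes are $c$-tame with $c$ independent of $t$. The
class $B_Y$ is not big, since otherwise $W$ would have an invariant big class
and $\delta(f)$ would be $1$. Hence $\vol(L)\to0$ as $t\to\infty$.

We check the hypotheses of Proposition~\ref{prop:jets}. An invariant rational
vector field has no poles on $Y$, so it is zero. Condition (i) is clear, and
(ii) follows from (a) and Lemma~\ref{lem:gap}. For (iii), let $Y'$ be the ample
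model of $L_Y$ \cite{BCHM}, with ample class $L'$. It has canonical
singularities and trivial canonical class, so $T_{Y'}$ is semistable of degree
zero. Let $\Gamma$ be a general complete intersection of members of $|lL'|$,
with $l$ large and divisible. Then $T_{Y'}|_\Gamma$ is nef by the
Mehta--Ramanathan theorem. Since $W\dto Y'$ is a contraction, $\Gamma$ has a
neighbourhood $U$ that is isomorphic to an open subset of $W$. We have
$L\cdot\Gamma=l^{d-1}\vol(L)$ and $q=l^d\vol(L)$, so (iii) holds.

By (a), the base $S$ given by Proposition~\ref{prop:jets} is a point. So the
divisor of $u$ is invariant, and hence supported on $\Sigma$.
\end{proof}

\begin{corollary}\label{cor:irr}
Let $Y\dto W$ be an equivariant, dominant, generically finite map to a smooth
projective variety on which $f$ is an automorphism. Put $P=\PP(\Omega_W)$.
\begin{parts}
\Part{(a)} The map $f$ is primitive on $W$, and no $\Sym^k\Omega_W$ has a nonzero
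invariant subsheaf of smaller rank.
\Part{(b)} No invariant proper closed subset of $P$ dominates $W$. There are no
nonconstant invariant rational functions and no nonzero invariant rational
vector fields on $P$.
\Part{(c)} The only nontrivial invariant fibration of $P$ is $\pi:P\to W$.
\end{parts}
\end{corollary}

\begin{proof}
The objects in question pull back to $Y$ over a dense open set. So (a) follows
from Proposition~\ref{prop:parallel}, because the symmetric powers of the
standard representations of $\mathrm{SU}(d)$ and $\mathrm{Sp}(d/2)$ are
irreducible.

The first claim of (b) follows by applying (a) to the ideal of the subset on the
generic fibre. Consequently invariant functions and vector fields are regular
along the generic fibre, and invariant saturated subsheaves of equivariant
bundles are subbundles there. An invariant function thus comes from $W$ and is
constant. An invariant vector field projects to one on $W$, so it is vertical by
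(a). Its zero locus is then invariant and dominates $W$, so it is all of $P$.

For (c), choose a regular model for the base of the fibration. The indeterminacy
locus is invariant, so the fibration restricts to a morphism on the generic
fibre $\PP^{d-1}$ of $\pi$. This morphism is constant or finite. If it is
constant, the fibration is $\pi$, by primitivity.

Suppose that it is finite. The tangent sheaf of the fibration then projects
isomorphically, along the generic fibre, onto a nonzero invariant subbundle
$\Fcal\subset\pi^*T_W$. Apply Proposition~\ref{prop:parallel}(b) to
$\pi_*\Fcal(m)\subset T_W\otimes\Sym^m\Omega_W$ for large $m$. It shows that on
a general fibre $\Fcal$ is homogeneous under the complexified holonomy group. A
nonzero subspace that is stable under the stabilizer of a line in
$\mathrm{SL}_d$ or $\mathrm{Sp}_d$ contains that line. So $\Fcal$ contains the
tautological line $\Ocal(-1)$.

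We obtain an invariant lift of $\Ocal(-1)$ to $T_P$ that is regular on the
generic fibre. Such a lift is the geodesic spray of a rational projective
connection. Pull it back to $Y$, and take the unique torsion-free connection in
its projective class that preserves the volume form. This connection is
invariant, so it has no poles on $Y_{\rm reg}$. It extends to the orbifold
charts that cover $Y$ in codimension two. By Atiyah's theorem, applied on a
general complete intersection surface, the orbifold class $c_2(Y)$ has degree
zero. By \cite{LT}, $Y$ has a quasi-\'etale cover by an abelian variety. This
contradicts Theorem~\ref{thm:quoted}(b).
\end{proof}

\section{A terminal model}\label{sec:terminal}

A regular model of $Y$ need not be a Calabi--Yau pair. We now use $(X,\Delta)$
to find a good model of a finite quotient. Let $G_1\subset G$ be the stabilizer
of the field $\CC(Y)$.

\begin{proposition}\label{prop:terminal}
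An iterate of $f$ acts as an automorphism on a Calabi--Yau pair $(V,\Delta_V)$
such that $V$ is $\QQ$-factorial, terminal, and has function field
$\CC(Y)^{G_1}$.
\end{proposition}

\begin{proof}
The group $G_1$ acts on the Chow model in Remark~\ref{rem:chow}, so
$\CC(Y)^{G_1}$ has a regular model $W$. A power of the volume form of $Y$
descends to $W$. We write $K_W$ for the invariant canonical $\QQ$-divisor that
it defines, and $a(E)>0$ for the log discrepancy that it assigns to a divisor
$E$ over $W$. Our task is to contract the components of $K_W$ with positive
coefficient.

Let $\phi_1,\dots,\phi_m:\hat X\dto W$ be the $G$-conjugates of the projection.
They factor through $m$ distinct factors of $\hat X$. For a $\QQ$-divisor $M$ on
$W$ and a normalized divisorial valuation $v$ of $\CC(\hat X)$, put
$v[M]=\sum_iv(\phi_i^*M)$. Define a $\QQ$-divisor $M_X$ on $X$ as follows. Its
coefficient at a prime divisor is $v[M]/e$, where $v$ lies over that divisor
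with ramification index $e$.

\Step{Step 1. We have $(K_W)_X\le0$ coefficientwise.}
Let $v$ lie over a prime divisor of $X$, so that $a(v)\le e$. The restriction of
$v$ along $\phi_i$ is $n_i\ord_{E_i}$ for a divisor $E_i$ over $W$, or is
trivial, in which case we put $n_i=0$.

On $\hat X$, the form $\varpi$ is a power of the wedge of the volume forms of
the factors. Along a divisor with local equation $t$, each of these forms is
$t^a$ times a logarithmic form, where $a>0$ is the log discrepancy. Logarithmic
forms pull back to logarithmic forms, so $a(v)\ge\sum n_ia(E_i)$. Since $W$ is
smooth, $\ord_{E_i}(K_W)\le a(E_i)-1$. Therefore
\[
 v[K_W]\le e-\sum n_i .
\]
If all $n_i$ vanish, then $v[K_W]=0$. Suppose that some $n_i>0$. The inertia
group of $v$ has order $e$ and permutes the $\phi_j$. If the orbit of $\phi_i$
has $l$ elements, then its stabilizer has order $e/l$ and fixes
$\phi_i^*\CC(W)$. So $e/l$ divides $n_i$, and this orbit contributes at least
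$e$ to the sum. Hence $v[K_W]\le0$.

\Step{Step 2. A base locus.}
Let $E$ be a component of $K_W$ with positive coefficient. Let $v_0$ be the
valuation given by the product of a divisor over $Y$ lying above $E$ with all
the other factors of $\hat X$. After iterating, $v_0$ is invariant. Put
\[
 \theta(M)=v_0[M]-v_0(M_X),
\]
which makes sense because $X$ is $\QQ$-factorial. This functional is linear and
$f$-invariant. It vanishes on principal divisors, since
$\prod\phi_i^*h\in\CC(X)$ for $h\in\CC(W)$. By Step 1, $\theta(K_W)>0$. On the
other hand, $\theta(M)\le0$ if $M$ is effective and does not contain $E$.

Iterate again so that Lemma~\ref{lem:mmp} applies, and use its notation. Choose
$\e$ so small that $\theta(K_W)+\e\theta(H)>0$ for each of the finitely many
$E$. Since $\theta(A_n)=\theta(H)$, every $E$ lies in the stable base locus of
$K_W+\e A_n$ for every $n$.

\Step{Step 3. The program.}
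For large $n$, run a $(K_W+\e A_n)$-minimal model program with scaling. It
terminates \cite{BCHM}, and it is equivariant by Lemma~\ref{lem:mmp}. It cannot
end in a Mori fibre space: by primitivity the base would be a point, and Picard
number one would give $\delta(f)=1$. So it ends in a good minimal model $V$, and
every $E$ is contracted. The variety $V$ is terminal, because we may start from
a terminal pair with a general boundary in the class $\e A_n$. Let $\Delta_V$ be
minus the pushforward of $K_W$. It is effective and invariant, and the pair is
klt because all the numbers $a(E)$ are positive.
\end{proof}

\section{The numerical dimension of an eigenclass}\label{sec:num}

Let $\mu:W\to V$ be an equivariant resolution that is an isomorphism over
$V_{\rm reg}$, and put $P=\PP(\Omega_W)$. Corollary~\ref{cor:irr} applies to
$W$. We first upgrade a single section to weak positivity.

\begin{lemma}\label{lem:wp}
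Let $N$ be a $c$-tame class on $W$ such that $K_W\le N$ and $\zeta+N$ is
pseudo-effective. Then $\Omega_W\tw{CN}$ and $T_W\tw{CN}$ are weakly positive,
where $C$ depends only on $d$ and $c$.
\end{lemma}

\begin{proof}
After doubling $N$, we may assume that $\zeta+N$ is big. Choose a nonzero
$s\in H^0(\Sym^m\Omega_W\otimes\Ocal(mN))$, with $m$ large and divisible. Put
$\eta=1/(4d)$. On the generic fibre $\PP^{d-1}$, let $\Xi$ be the locus where
$s$ has multiplicity at least $\eta m$, and let $I$ be its ideal. The
containment $I^{((d-1)t)}\subset I^t$ of \cite{ELS} shows that $I$ has a nonzero
element in a degree $k$ that depends only on $d$.

The subspaces $I_k+f^*I_k+\dots+(f^j)^*I_k$ of the generic fibre of
$\Sym^k\Omega_W$ stabilize by the time $j=J:=\rank\Sym^k\Omega_W$. The limit is
invariant, so it is everything, by Corollary~\ref{cor:irr}(a). Thus at each
point of the generic fibre, one of $s,f^*s,\dots,(f^J)^*s$ has multiplicity less
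than $\eta m$. Put $C_0=c^J+1$. After taking powers and multiplying by sections
from $W$, we may regard all of these as sections of
$\Sym^m\Omega_W\otimes\Ocal(mC_0N)$.

Let $u$ be the least nonnegative number for which $\Omega_W\tw{uN}$ is weakly
positive. As $T_W=\bigwedge^{d-1}\Omega_W\otimes\Ocal(-K_W)$, the twist
$T_W\tw{(du+1)N}$ is weakly positive. So for rational $u'>du+1$, and after
replacing $m$ by a multiple, $\Sym^{\eta m}T_W\otimes\Ocal(\eta mu'N)$ is
generically generated. Contract its sections with ours. This produces all
derivatives of order $\eta m$ along the generic fibre. By Euler's formula, they
have no common zero there. Hence
\[
 u\le\frac{C_0+\eta(du+1)}{1-\eta}\le\frac43(C_0+1)+\frac u3 ,
\]
and so $u\le2(C_0+1)$.
\end{proof}

Such a twist cannot have arbitrarily small volume.

\begin{lemma}\label{lem:lower}
For each $c$ there is a positive lower bound for the volumes of the $c$-tame
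classes $N$ such that $\Omega_W\tw N$ and $T_W\tw N$ are weakly positive.
\end{lemma}

\begin{proof}
Suppose that $\vol(N)$ is very small. We apply Proposition~\ref{prop:jets} to
$P$, with
\[
 n=2d-1,\qquad B=\zeta,\qquad L=2\zeta+4dN .
\]
Implied constants depend only on $d$ and $c$. The classes $\zeta+N$ and
$dN-K_W$ are pseudo-effective, and $K_P=2K_W-d\zeta$. It follows that $L$ is
$2c$-tame and that (i) holds.

For divisible $k$, let $\rho$ be the rank of $\Sym^{2k}\Omega_W$. Weak
positivity gives generically bijective maps
\[
 \Ocal\bigl((4d-3)kN\bigr)^{\oplus\rho}\longrightarrow\pi_*\Ocal(kL)
 \longrightarrow\Ocal\bigl((4d+3)kN\bigr)^{\oplus\rho}.
\]
So $\vol(L)\asymp\vol(N)$. Moreover, an effective divisor equivalent to $L$ has
multiplicity at most $(4d+3)\wid(N)$ along a very general fibre of $\pi$. By
primitivity and Lemma~\ref{lem:gap}, this is $O(\vol(N)^{1/d})$. Since $d<n$, it
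is smaller than $v=\vol(L)^{1/n}$. Now apply Lemma~\ref{lem:gap} on $P$ with
$s=2v$. The only possible fibration is $\pi$, by Corollary~\ref{cor:irr}(c), and
we have just excluded it. So $\wid(L)\ll v$, which is (ii).

For (iii), take a Fujita approximation of $L$ by an ample class $L'$ on a
modification $U$ of $P$. By the orthogonality estimate of \cite{BDPP}, we can
arrange that $L'^n\ge\frac12\vol(L)$ and $L\cdot L'^{n-1}\le2\vol(L)$. Let
$\Gamma$ be a very general complete intersection of members of $|lL'|$. Then
$(L\cdot\Gamma)^n\ll v^nq^{n-1}$. The twist $\pi^*T_W\tw N$ is nef on $\Gamma$,
the bundle $T_{P/W}$ is a quotient of $\pi^*T_W\otimes\Ocal(\zeta)$, and
$(\zeta+N)\cdot\Gamma\ge0$. So $T_P\tw{2N}$ is nef on $\Gamma$, and hence so is
$T_P\tw L$.

Corollary~\ref{cor:irr}(b) supplies the remaining hypotheses. We obtain $S$,
$m\ne0$ and $u$. By Corollary~\ref{cor:irr}(c), $S$ is a point or $W$. So the
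divisor of $u$ on the generic fibre of $\pi$ is invariant. It has degree
$m\ne0$, contrary to Corollary~\ref{cor:irr}(b).
\end{proof}

\begin{theorem}\label{thm:half}
Let $D\not\equiv0$ be a nef class on $V$ that is an eigenvector of $f^*$. Then
$\nu(D)\ge d/2$.
\end{theorem}

\begin{proof}
Suppose that $k=\nu(D)<d/2$. Then $1\le k\le d-2$. Let $H$ be very ample on $V$,
and for $t\ge1$ put
\[
 L_t=H+tD,\qquad a_t=(L_t^d)^{1/d}\asymp t^{k/d}.
\]
All constants below are independent of $t$. We use the same letters for
pullbacks to $W$. There is $c$ such that $cL_t-f^*L_t$ and $cL_t-f_*L_t$ are
nef. Write $K_W=\mu^*K_V+E$, where $E$ is effective, exceptional and invariant.
As $K_V\equiv-\Delta_V$, we have $K_W\le E$.

The sheaf $\Omega_V$ is contained in the orbifold cotangent sheaf of
$(V,\Delta_V)$. That sheaf has degree zero and is generically semipositive
\cite[Theorem~2.1]{CP1}. Therefore
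\begin{equation}\label{eq:slope}
 \text{subsheaves of $\Omega_V$ have degree $\le0$ for every ample class.}
\end{equation}

\Step{Step 1. The twist $\Omega_W\tw{C_1(L_t/a_t+E)}$ is weakly positive.}
Choose a rational class $L$ with $L-L_t$ and $2L_t-L$ ample. Let
$\Gamma\subset V_{\rm reg}$ be a general complete intersection curve cut out by a
large multiple of $L$. By \eqref{eq:slope} and the Mehta--Ramanathan theorem,
$\Omega_V|_\Gamma$ has no subbundle of positive degree. For large divisible $m$
and all $j$, Lemma~\ref{lem:count} then gives
\[
 h^0\bigl(W,\Sym^j\Omega_W\otimes\Ocal(2mL)\bigr)
 \le3^dm^dL^d\cdot\rank\Sym^j\Omega_W .
\]
So vanishing to order $J$ along the diagonal imposes at most $3^dJ^dm^dL^d$
conditions on sections of $mL\boxtimes mL$. The space of all sections has
dimension asymptotic to $(m^dL^d/d!)^2$. Hence some nonzero section vanishes
along the diagonal to an order $j\ge C^{-1}ma_t$. Its leading term is a nonzero
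section of $\Sym^j\Omega_W\otimes\Ocal(2mL)$. Thus $\zeta+4CL_t/a_t$ is
pseudo-effective, and Lemma~\ref{lem:wp} applies.

\Step{Step 2. The product $K_V\cdot D^k$ is numerically trivial.}
Taking determinants in Step 1 and pushing forward gives
$\Delta_V\le dC_1L_t/a_t$. Intersect with $D^kH^{d-k-1}$ and let $t\to\infty$.
We get $\Delta_V\cdot D^kH^{d-k-1}=0$. Since $\Delta_V$ is effective, the same
holds with $H^{d-k-1}$ replaced by any product of nef classes, and hence of
arbitrary classes.

\Step{Step 3. We have $c_2(V)\cdot D^kH^{d-k-2}\le0$.}
Here $c_2(V)=\mu_*c_2(W)$; recall that $V$ is smooth in codimension two. Let
$S\subset V_{\rm reg}$ be a general complete intersection surface whose class is
proportional to $D'^kH^{d-k-2}$, where $D'$ is a rational ample class near $D$.
Let $N$ be a rational class with $N-C_1L_t/a_t$ and $2C_1L_t/a_t-N$ ample.

On $\PP(\Omega_V|_S)$ put $Q=\zeta+N$. Then $Q+2H$ is nef. By Step 1, on a
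modification we can write $Q=Q_0+F$, where $Q_0$ is nef and $F$ is effective and
lies over a proper closed subset of $S$. In particular $F\cdot H^2=0$. For
$1\le i\le d$ we get
\[
 F\,Q^iQ_0^{d-i}=F\,(Q+2H)^iQ_0^{d-i}-2i\,F\,H\,Q^{i-1}Q_0^{d-i}
 \ge-2d\,F\,H\,Q^{i-1}Q_0^{d-i},
\]
because $F\,H\,Q^{i-1}Q_0^{d-i}=F\,H\,(Q+2H)^{i-1}Q_0^{d-i}\ge0$. Also
$F\,Q_0^d\ge0$. Summing over $i$ gives
\[
 Q^{d+1}\ge Q^{d+1}-Q_0^{d+1}\ge-2d\,H\,(Q^d-Q_0^d)\ge-2d\,H\,Q^d .
\]
In terms of Chern classes, this says
\[
 (c_1^2-c_2)(\Omega_V\tw N)\cdot S\ge-2d\,(K_V+dN)\cdot H\cdot S .
\]
Normalize and let $D'\to D$. By Step 2 the terms that contain $K_V$ disappear.
As $D^{k+1}\equiv0$, the terms that contain $N$ are $O(1/a_t)$. Letting
$t\to\infty$ proves Step 3.

\Step{Step 4. A twist of small volume.}
Put $L=L_t/a_t$, so that $L^d=1$, and put $\tau=t^{k/d-1/2}$. Note that
$\tau\to0$, since $k<d/2$. By Steps 2 and 3,
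\[
 (2c_2(W)-K_W^2)\cdot L^{d-2}\le Ct^{k-1}a_t^{2-d}\ll\tau^2,\qquad
 |K_W\cdot L^{d-1}|\ll t^{k-1}a_t^{1-d}\ll\tau .
\]
With \eqref{eq:slope}, this shows that all Harder--Narasimhan slopes of
$\Omega_W$ are $O(\tau)$. These bounds persist when $L$ is replaced by a
sufficiently close ample class on $W$. Proposition~\ref{prop:curv} gives a
pseudo-effective class $N_0$ such that $\zeta+N_0$ is pseudo-effective and
$N_0\cdot L^{d-1}\ll\tau$.

For pseudo-effective $M$ we have $f^*M\cdot L^{d-1}\le c^{d-1}M\cdot L^{d-1}$.
Fix $c'$ larger than both $2c^{d-1}$ and the norm of $f^*$ on $N^1(W)$, and put
\[
 N=\sum_{i\ge0}c'^{-i}(f^i)^*(N_0+\tau L+E).
\]
This class is $c'$-tame and satisfies the hypotheses of Lemma~\ref{lem:wp}. By
the Khovanskii--Teissier inequality,
\[
 \vol(N)\le(N\cdot L^{d-1})^d\ll\tau^d .
\]
For large $t$, Lemmas~\ref{lem:wp} and~\ref{lem:lower} contradict each other.
\end{proof}

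\section{Proof of Theorems \ref{thm:main} and \ref{thm:structure}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Proposition~\ref{prop:split} gives the product. Fix a factor with
$\delta(f_i)>1$, and let $V$ be as in Proposition~\ref{prop:terminal}. Write $f$
for the induced automorphism, and put $\delta_\pm=\delta(f^{\pm1})>1$. The
Perron--Frobenius theorem gives nonzero nef classes $D_\pm$ on $V$ with
$f^*D_\pm\equiv\delta_\pm^{\pm1}D_\pm$. By Theorem~\ref{thm:half}, both have
numerical dimension at least $d/2$.

We use a lemma of Dinh and Sibony \cite[Lemme~4.4]{DS} on the resolution $W$.
Let $\Theta$ be a product of at most $d-2$ nef classes, and let $D,D'$ be nef.
The lemma says that if $\Theta D$ and $\Theta D'$ are nonzero eigenvectors with
different eigenvalues, then $\Theta DD'\ne0$. By induction on $i+j$, it gives
$D_+^iD_-^j\ne0$ whenever $i\le\nu(D_+)$, $j\le\nu(D_-)$ and $i+j\le d$. A
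nonzero class of top degree has eigenvalue $1$, so only one such pair $(i,j)$
can satisfy $i+j=d$. Hence $\nu(D_+)=\nu(D_-)=k$ with $d=2k$, and
$D_+^kD_-^k>0$. Therefore $D_++D_-$ is big and $\delta_+=\delta_-$. This proves
(b).

For $j\le k$, the eigenclass $D_+^j$ gives $\lambda_j(f)\ge\delta_+^j$, and
log-concavity gives equality. The same applies to
$\lambda_{d-j}(f)=\lambda_j(f^{-1})$. Dynamical degrees are unchanged by
generically finite equivariant maps \cite{DN}, so (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\delta(f)>1$. Neither the density of the orbit nor the
conclusion changes when we iterate $f$. A dense orbit excludes nonconstant
invariant functions, so Theorem~\ref{thm:structure} applies. Its varieties and
maps come from resolutions, minimal models, finite covers and Chow varieties,
and can be taken over $\Qbar$.

By \cite{DN}, $\delta(f)$ is the largest of $\delta(f_A)$ and the $\delta(f_i)$.
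Choose a factor that attains the maximum, and let $T$ be $A$ or the
corresponding variety $V$. Taking the closure of a graph, we get a normal
projective variety $X^\sharp$ with an automorphism and surjective equivariant
morphisms $X^\sharp\to X$ and $X^\sharp\to T$, the first generically finite.

Lift $x$ to $x^\sharp$, and let $y\in T$ be its image. Both points have dense
orbits. The pullback of $H$ to $X^\sharp$ is big, so its height dominates a
multiple of an ample height outside a proper closed subset. The orbit lies
outside that subset infinitely often, and the limits defining arithmetic degrees
exist. Hence
\[
 \alpha(f,x)=\alpha(f,x^\sharp)\ge\alpha(f,y).
\]
It remains to show that $\alpha(f,y)\ge\delta:=\delta(f)$. If $T=A$, this is
\cite[Theorem~2]{Sil}.

Let $T=V$. Its irregularity is zero, so $f^*D_\pm\sim_\RR\delta^{\pm1}D_\pm$.
Telescoping gives a real number $\hat h$ such that, for $n\ge0$,
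\[
 h_{D_+}(f^n(y))=\delta^n\hat h+O(1),\qquad h_{D_-}(f^n(y))=O(1).
\]
As $D_++D_-$ is big, its height dominates a multiple of an ample height, up to a
constant, outside a proper closed subset. If $\hat h\le0$, then infinitely many
points of the orbit have bounded height. They are all defined over one number
field, so this contradicts Northcott's theorem. Thus $\hat h>0$ and
$\alpha(f,y)\ge\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:endo}]
The map $f$ is \'etale, because $K_X\equiv0$. The intersection of all subgroups
of $\pi_1(X)$ of index at most $N$ has finite index and is mapped into itself by
every endomorphism. So $f$ lifts to the corresponding cover. For large $N$ this
cover is $A\times Y$, where $A$ is abelian and $Y$ is simply connected with
trivial canonical class. The lift preserves the Albanese projection, and
$\operatorname{Aut}(Y)$ is discrete. So the lift is $f_A\times f_Y$, with $f_Y$
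an automorphism. Now use \cite[Theorem~2]{Sil} for $f_A$,
Theorem~\ref{thm:main} for $f_Y$, and the lemmas on finite maps and products in
\cite[Section~3]{Sil}.
\end{proof}

\section{Two auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Proposition~\ref{prop:jets}]
Subscripts $1$ and $2$ denote pullback from the two factors of $Y\times Y$. Let
$Z=\PP(\Ocal\oplus\Ocal(B_1-B_2))$, with tautological class $\xi$, and put
$M=\xi+L_1+L_2$. For divisible $m$,
\begin{equation}\label{eq:weights}
 H^0(Z,mM)=\bigoplus_{a=0}^mH^0(Y,mL+aB)\otimes H^0(Y,mL-aB).
\end{equation}
The group $\GG_m$ acts on the fibres of $Z$. The maps $f\times1$ and $1\times f$
lift to $Z$ and commute with this action. Since $\xi$ is effective, $M$ is
$c$-tame for all of these automorphisms.

\begin{claim}\label{claim}
There is $C_1=C_1(n,c)$ such that $\e(M)\le C_1v$ whenever $v$ is small.
\end{claim}

Put $\sigma=C_1v$ and suppose that $\e(M)>\sigma$. Fix a very general $z\in Z$,
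lying over $(y,y')$, and an $m_0$ such that $m_0M$ separates jets of order at
least $\sigma m_0$ at $z$. Let $E$ be the exceptional divisor of the blowup of
$Y$ at $y$. By (ii), $L-2cvE$ is not pseudo-effective. By \cite{BDPP} there is a
product $\gamma$ of $n-1$ ample classes on a further smooth modification with
\begin{equation}\label{eq:gamma}
 0<L\cdot\gamma<2cv\,E\cdot\gamma .
\end{equation}
By (i), $|B\cdot\gamma|\le L\cdot\gamma$ and $K_Y\cdot\gamma\le L\cdot\gamma$.

Spread out these data and reduce to an algebraically closed field of large
characteristic $p$. The intersection numbers, the separation of jets by $m_0M$,
and the ampleness of $T_Y\tw{2L}$ on $\Gamma$ all survive. Choose a multiple $m$
of $m_0$ with
\[
 (2n+1)p/\sigma\le m\le(2n+2)p/\sigma .
\]
Products of sections show that $mM$ separates jets of order $(2n+1)p$ at $z$. So
its sections span $\Ocal_z/\gm_z^{[p]}$, where $\gm_z^{[p]}$ is generated by the
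$p$-th powers of elements of $\gm_z$. With a fibre coordinate $w$ equal to $1$
at $z$, this ring is
\[
 \bigl(\Ocal_{(y,y')}/\gm_{(y,y')}^{[p]}\bigr)[w]/(w^p-1).
\]
It is graded by the exponent of $w$ modulo $p$. Hence the summands of
\eqref{eq:weights} with $p\mid a$ span $\Ocal_{(y,y')}/\gm_{(y,y')}^{[p]}$.

Let $\operatorname{Fr}$ be the Frobenius of $Y$, and put
$\Ecal=\operatorname{Fr}_*\Ocal(mL)$ and $\rho=p^{2n}$. We have found integers
$0\le b_i\le m/p$ and sections
\[
 s_i\in H^0(\Ecal(b_iB)),\qquad t_i\in H^0(\Ecal(-b_iB)),\qquad1\le i\le\rho,
\]
such that the $s_i\boxtimes t_i$ form a basis of the fibre of
$\Ecal\boxtimes\Ecal$ at $(y,y')$. Their determinant cuts out an effective
divisor $G$ on $\{y\}\times Y$.

The bundle $\operatorname{Fr}^*\Ecal$ has a filtration with graded pieces
$\mathsf T^l\otimes\Ocal(mL)$ for $0\le l\le n(p-1)$. Here
$\mathsf T^l\subset\Omega_Y^{\otimes l}$ is the truncated symmetric power
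\cite{Sun}, and the ranks add up to $p^n$. Computing $c_1(\Ecal)$ from this
filtration gives
\[
 G\equiv\rho\Bigl(\frac mpL+\frac{p-1}{2p}K_Y\Bigr)-\Bigl(\sum b_i\Bigr)B,
 \qquad
 G\cdot\gamma\le\rho\Bigl(\frac{2m}p+\frac12\Bigr)L\cdot\gamma .
\]

On the diagonal the twists by $B$ cancel. So there the $s_i\boxtimes t_i$ are
global sections of
$\Ecal\otimes\Ecal=\operatorname{Fr}_*(\operatorname{Fr}^*\Ecal\otimes\Ocal(mL))$.
Tensor powers of ample twisted bundles on a curve are nef in every
characteristic. Hence line subbundles of $\mathsf T^l\otimes\Ocal(2mL)$ on
$\Gamma$ have degree at most $(2m+2np)L\cdot\Gamma$. For large $p$,
Lemma~\ref{lem:count} and (iii) give
\[
 h^0(\Ecal\otimes\Ecal)\le2c\,p^n\bigl((2m+2np)v\bigr)^n
 \le2c\rho\Bigl(\frac{4n+4}{C_1}+2nv\Bigr)^n .
\]
This is at most $\rho/2$ if $C_1$ is large and $v$ is small. So the sections
$s_i\boxtimes t_i$ have rank at most $\rho/2$ at $(y,y)$, and $G$ has
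multiplicity at least $\rho/2$ at $y$. Intersecting with $\gamma$ and using
\eqref{eq:gamma}, we get
\[
 \frac12\le2cv\Bigl(\frac{2m}p+\frac12\Bigr)\le c\Bigl(\frac{8n+8}{C_1}+v\Bigr).
\]
This is false for large $C_1$ and small $v$, which proves Claim~\ref{claim}.

We return to characteristic zero. By (i), the classes $L\pm tB$ are at least
$L/2$ for $0\le t\le\frac12$, and at most $2L$ for $0\le t\le1$. So
\eqref{eq:weights} gives $\vol(M)\gg v^{2n}$, and hence
$\wid(M)\gg v^{2n/(2n+1)}$. For small $v$, Lemma~\ref{lem:gap} therefore applies
to $M$ with $s=(C_1+4c+1)v$. It gives a nontrivial fibration of $Z$ that is
invariant under $\GG_m$, $f\times1$ and $1\times f$.

A general fibre of it does not contain the $\GG_m$-orbits of its points. Indeed,
suppose that a section of $mM$ vanishes to order $sm$ along a very general
orbit. Then each of its components in \eqref{eq:weights} vanishes to order
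$sm>4m\wid(L)$ at the point of $Y\times Y$ below, and so is zero. This
contradicts Lemma~\ref{lem:gap}(b). Thus the tangent foliation $\Vcal$ of the
fibration does not contain the $\GG_m$-direction.

Suppose first that $\Vcal$ is generically injective under the differentials of
both projections $Z\to Y$. Fix a general point $y'$ of the second factor. The
image of $\Vcal$ in $T_{y'}Y$ defines a rational map from the first factor to a
Grassmannian. This map is $f$-invariant, hence constant. Lift a nonzero vector
of this constant subspace to $\Vcal$, and project it to the first factor. The
result is a nonzero invariant rational vector field on $Y$, contrary to
hypothesis.

By symmetry, we may therefore assume that the fibres of our fibration meet a
general fibre of the second projection in positive dimension. The latter fibre
is a compactification of the $\GG_m$-torsor $Y^\circ$ of $B$. We get a fibration
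$Y^\circ\dto S^\circ$ with $\dim S^\circ\le n$ that is invariant under $f$ and
$\GG_m$, and $\GG_m$ acts nontrivially on $S^\circ$. Write
$\CC(S)=\CC(S^\circ)^{\GG_m}$, so that $\dim S<n$. The field $\CC(S^\circ)$
contains a function $u$ that is homogeneous of nonzero weight. It is a rational
section of a nonzero multiple of $B$, and $f^*u/u$ has weight zero, so it lies
in $\CC(S)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curv}]
Let $\tau'>0$, and suppose that $\zeta+N$ is not pseudo-effective for any $N$ in
the compact convex set
\[
 \{N\ge0: N\cdot L^{d-1}\le\tau'\}.
\]
We show that $\tau'\ll\tau$. By \cite{BDPP}, some movable curve class on $\PP(E)$
is negative on all these classes $\zeta+N$. By \cite{WN}, movable classes are
limits of classes of closed, smooth, strictly positive forms of bidimension
$(1,1)$. So we may take the class to be represented by such a form $\Phi$.

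The fibre integral $\Theta=\pi_*\Phi$ is a closed, strictly positive
$(d-1,d-1)$-form on $W$. Rescale so that the maximum of $N\cdot\Theta$, over
$N\ge0$ with $N\cdot L^{d-1}\le1$, equals $1$. Then
\begin{equation}\label{eq:sep}
 \zeta\cdot\Phi<-\tau',\qquad
 N\cdot\Theta\le N\cdot L^{d-1}\quad\text{for all $N\ge0$.}
\end{equation}
Choose a K\"ahler form $\omega_0$ in $L$, and put
$\Theta'=\Theta+(1-L\cdot\Theta)\omega_0^{d-1}$. Then $\Theta'\ge\Theta$ and
$L\cdot\Theta'=1=L^d$. For every prime divisor $F$ we have
\[
 F\cdot\Theta'\le2F\cdot L^{d-1}<d\,F\cdot L^{d-1}.
\]
For a closed, strictly positive $(d-1,d-1)$-form $\Theta'$, these are exactly the
numerical conditions in the theorem of Fang and Ma \cite[Theorem~1.10]{FM}. It
provides a K\"ahler form $\omega$ in $L$ with
\[
 \omega^d=\Theta'\wedge\omega\ge\Theta\wedge\omega .
\]

By the Atiyah--Bott formula \cite[Theorem~2]{Jac}, the infimum of
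$\|\Lambda_\omega F_h\|_{L^2}^2$ over Hermitian metrics $h$ on $E$ is a fixed
multiple of the sum of the squares of the Harder--Narasimhan slopes. Here $F_h$
is the Chern curvature. So we can choose $h$ with
$\|\Lambda_\omega F_h\|_{L^2}\ll\tau$. The Chern--Weil identity expresses
$\|F_h\|_{L^2}^2$ as a combination, with positive constant coefficients, of
$\|\Lambda_\omega F_h\|^2_{L^2}$ and $(2c_2-c_1^2)\cdot L^{d-2}$. Hence
$\|F_h\|_{L^2}\ll\tau$.

The induced metric on $\Ocal_{\PP(E)}(1)$ has curvature at least
$-C|F_h|_\omega\,\pi^*\omega$. Therefore
\[
 -\zeta\cdot\Phi\le C\int_W|F_h|_\omega\,\omega\wedge\Theta
 \le C\int_W|F_h|_\omega\,\omega^d\le C\|F_h\|_{L^2}\ll\tau .
\]
With \eqref{eq:sep}, this gives $\tau'\ll\tau$.
\end{proof}

\end{document}
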